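# Carmichael numbers from smooth shifted primes, without loss in the exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are at least $X^{0.7156}$ Carmichael numbers up to any large $X$. The previous record was $X^{0.3389}$. More generally, if $\theta<1/2$ and $x^{1-o(1)}$ primes $p\le x$ have $p-1$ free of prime factors above $x^\theta$, then there are at least $X^{1-\theta-o(1)}$ Carmichael numbers up to $X$. Hence Erdős's conjecture that there are $X^{1-o(1)}$ Carmichael numbers follows from his conjecture on smooth shifted primes, a proof of which has recently been announced. We also show that every large interval $(X,X+X^{1-c}]$ contains Carmichael numbers. Finally, we determine all nonzero $a,b$ for which infinitely many squarefree composite $n$ satisfy $p-a\mid n-b$ for every prime $p\mid n$. This answers a question of Alford, Granville and Pomerance.

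## 1. Introduction

Let $a,b$ be nonzero integers. An **$(a,b)$-number** is a squarefree composite positive integer $n$ such that $p-a\mid n-b$ for every prime $p\mid n$. By Korselt's criterion, the $(1,1)$-numbers are the Carmichael numbers. The $(-1,-1)$-numbers are the Lucas–Carmichael numbers.

Let $C(X)$ count the Carmichael numbers up to $X$, and let $P^+(m)$ be the largest prime factor of $m$. The letters $p,q,\ell$ denote primes. Write $S(a,\theta)$ for the statement
$$\#\{p\le x:\ P^+(p-a)\le x^\theta\}\ge x^{1-o(1)}\qquad(x\to\infty).$$
Baker and Harman [BH] proved this for $\theta>0.2961$. Lichtman [Li, Theorem 1.1] proved it for every $a\ne0$ and every $\theta>15/(32\sqrt e)=0.28431\ldots$.

### Previous results

**Counting.** Erdős [E2] conjectured that $C(X)=X^{1-o(1)}$. Alford, Granville and Pomerance [AGP] proved $C(X)>X^{2/7}$ for large $X$. Harman [Ha] raised the exponent past $1/3$, and Lichtman [Li] raised it to $0.3389$.

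All these exponents have the form $B(1-\theta)$, where $B$ measures our knowledge of primes in progressions. Harman's value is $B=0.4736$, and the Generalized Riemann Hypothesis would give only $B=1/2$. The bound $X^{1-o(1)}$ was known only under conjectures on primes in progressions that go well beyond GRH (see [AGP], [W3]). Shanks doubted that one could even find an $X$ with $C(X)>\sqrt X$ (see [GP]).

**Gaps.** Larsen [L1] proved that there are Carmichael numbers in $(X,X+X/(\log X)^{1/2-\varepsilon}]$ for all large $X$.

**Other pairs.** The problem for general $(a,b)$ was posed in [AGP], where the authors note that their method handles $b=1$.

- Wright [W1] settled $a=b=-1$. He obtained $\gg X^{K/(\log\log\log X)^2}$ Lucas–Carmichael numbers and elliptic Carmichael numbers up to $X$.
- Larsen [L2] obtained $X^{1/168-\varepsilon}$ Carmichael numbers in every admissible progression. He suggested that his method should also handle $a=\pm1$ with $b$ odd.
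- The case $a=b$ with $|a|>1$ was known only conditionally [W2, W3].

### New results

Say that a set of integers **has exponent $\gamma$ in short intervals** if, for some $c>0$ and all large $X$, it has at least $X^\gamma$ elements in $(X,X+X^{1-c}]$.

**Theorem 1.** *Suppose that every prime factor of $b$ divides $a$, as happens when $b=a$ or $b=\pm1$. If $0<\theta<1/2$ and $S(a,\theta)$ holds, then for every $\varepsilon>0$ the $(a,b)$-numbers have exponent $1-\theta-\varepsilon$ in short intervals.*

Lichtman's theorem gives the following unconditional result. Using [BH] instead gives the exponent $0.7038$.

**Corollary 2.** *For all large $X$ we have $C(X)\ge X^{0.7156}$. Moreover, there is $c>0$ such that $(X,X+X^{1-c}]$ contains at least $X^{0.7156}$ Carmichael numbers for all large $X$. The same holds for Lucas–Carmichael numbers, and for $(a,a)$-numbers with any $a\neq0$.*

**Corollary 3.** *If $S(1,\theta)$ holds for every $\theta>0$, then $C(X)=X^{1-o(1)}$.*

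The preprint [O, Theorem 1.2], as quoted in [LZ], asserts that for every fixed $0<\theta<1/4$ there are $x^{1-o(1)}$ primes $p\in(2x,5x]$ with $P^+(p-1)\le x^\theta$. That theorem and Corollary 3 together give Erdős's conjecture. The preprint is unrefereed and I have not verified it. None of the numbered results in this paper depends on it.

Next we treat all pairs $(a,b)$. When $a$ is odd and $b$ is even, let $T$ be the smallest set of primes that contains $2$ and, along with each $p$, contains every prime factor of $\gcd(p-a,b)$. Call $(a,b)$ **obstructed** if $a$ is odd, $b$ is even, and $\gcd(p-a,b)$ is not squarefree for some $p\in T$. For example, $(11,18)$ is obstructed.

**Theorem 4.** *If $(a,b)$ is obstructed, there are no $(a,b)$-numbers. Otherwise there are infinitely many, and they have exponent $1/2$ in short intervals.*

**Theorem 5.** *The elliptic Carmichael numbers have exponent $1/2$ in short intervals. So do the Carmichael numbers in any fixed reduced residue class.*

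Theorems 4 and 5 are unconditional. The method also gives the precise form of Erdős's conjecture (see [P]), provided shifted primes are smooth as often as typical integers are.

**Theorem 6.** *Suppose that, as $u\to\infty$, at least $e^{u^2}u^{-(1+o(1))u}$ primes $p\le e^{u^2}$ have $P^+(p-1)\le e^u$. Then*
$$C(X)=X^{1-(1+o(1))\log\log\log X/\log\log X}.$$

### The idea

Erdős [E1, E2] considered products of primes $p$ for which $p-1$ divides a small modulus $M$. His heuristic assumes that many of these products are $1 \bmod M$. We do not prove this. Instead we take a popular class modulo $M$, whichever it may be, and multiply by one large prime $\ell$ from the inverse class.

This creates one new condition, modulo the part $g$ of $\ell-1$ that is coprime to $M$. Unlike $M$, the modulus $g$ can be varied while the products stay fixed. The large sieve shows that the products are equidistributed modulo almost every $g$ that has no small prime factor.

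Two earlier ideas are related. Larsen [L2] uses a large sieve to show that products from one family of primes are equidistributed modulo the modulus attached to a second family. Wright [W3] adjoins one large prime, using a conjecture of Heath-Brown to make the new modulus tiny.

## 2. Standard tools

A star on a sum restricts it to primitive characters.

**The large sieve** [IK, Theorem 7.13]. For complex numbers $\rho(n)$,
$$\sum_{e\le G}\ \sum_{\chi \bmod e}^{*}\Big|\sum_{n\le N}\rho(n)\chi(n)\Big|^2\le (N+G^2)\sum_{n\le N}|\rho(n)|^2 .$$

**Gallagher's prime number theorem** ([Ga], in the form of [MV, Lemmas 4.1 and 4.3]). There are absolute constants $c_1,c_2,c_3\in(0,1)$ with the following property. Let $\exp(\sqrt{\log N})\le R\le N^{c_1}$.

At most one primitive character $\tilde\chi$ of conductor $\tilde f\le R$ has an $L$-function with a real zero $\beta\ge1-c_2/\log R$. If it exists, it is quadratic and $1-\beta\gg \tilde f^{-1/2}(\log\tilde f)^{-2}$. Put $\kappa=(1-\beta)\log R$ if $\tilde\chi$ exists, and $\kappa=1$ otherwise.

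For an interval $I\subset(0,N]$ of length $H\ge N/R$, put
$$\Delta(\chi)=\sum_{\ell\in I}\chi(\ell)\log\ell-\mathbf 1_{\chi=1}\sum_{n\in I}1+\mathbf 1_{\chi=\tilde\chi}\sum_{n\in I}n^{\beta-1}.$$
Then
$$\sum_{f\le R}\ \sum_{\chi\bmod f}^{*}|\Delta(\chi)|\ll\kappa H\exp\Big(-c_3\frac{\log N}{\log R}\Big).\tag{1}$$

**The fundamental lemma of the sieve** [IK, Lemma 6.3]. There is an absolute constant $c_4\geq 1$ with the following property. If $\Pi$ is a product of distinct primes from $[5,z]$, then there are real numbers $\lambda_d$, supported on divisors $d\le z^{c_4}$ of $\Pi$, such that
$$\sum_{d\mid n}\lambda_d\le\mathbf 1_{(n,\Pi)=1}\ \text{ for all }n,\qquad \sum_d\frac{\lambda_d}{\varphi(d)}\ge\frac9{10}\prod_{q\mid\Pi}\Big(1-\frac1{q-1}\Big).\tag{2}$$

In Section 7 we also use the Bombieri–Vinogradov theorem and the following sieve bound [HR, Theorem 3.12], which is uniform in $h\ge1$ and $y\ge2$:
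$$\#\{q\le y:\ hq+a\text{ is prime}\}\ll_a\frac h{\varphi(h)}\frac y{\log^2y}.\tag{3}$$

## 3. A sifted form of Linnik's theorem

The next lemma supplies the candidates for the last prime. For another use of sieve weights together with (1), see [GT].

**Lemma 7.** *There is an absolute constant $c_0\in(0,1)$ with the following property. Let $Y$ be large, $z=Y^{c_0}$ and $Y/z\le H\le Y$. Let $W\le z$ be a positive multiple of $6a$, and let $(v,W)=1$. Then there are*
$$\gg \frac{H}{W^2\log^2Y}$$
*primes $\ell\in(Y,Y+H]$ such that $\ell\equiv v\pmod W$ and every prime $q\le z$ dividing $\ell-a$ divides $W$.*

*Proof.* Let $\Pi$ be the product of the primes $q\le z$ with $q\nmid W$. On the group $\Gamma=(\mathbb Z/W\Pi\mathbb Z)^\times$ define
$$F_0(n)=\mathbf 1_{n\equiv v\ (W)}\,\mathbf 1_{(n-a,\Pi)=1},\qquad F(n)=\mathbf 1_{n\equiv v\ (W)}\sum_{d\mid n-a}\lambda_d .$$
Let $\widehat F(\chi)$ denote the mean of $F\bar\chi$ over $\Gamma$, and likewise for $F_0$. We identify each character of $\Gamma$ with the primitive character inducing it. Since $(a,\Pi)=1$, the mean of $F_0$ is
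$$U=\frac1{\varphi(W)}\prod_{q\mid\Pi}\Big(1-\frac1{q-1}\Big)\gg\frac1{W\log Y}.$$
By (2), $F\le F_0$ and $\widehat F(1)\ge0.9\,U$. So the mean of $|F-F_0|$ is at most $0.1\,U$, and for every $\chi$,
$$|\widehat F(\chi)-\widehat F_0(\chi)|\le0.1\,U,\qquad|\widehat F(\chi)|\le1.1\,U.\tag{4}$$

The term of $F$ indexed by $d$ depends only on $n\bmod Wd$. Hence $\widehat F(\chi)=0$ unless $\chi$ has conductor at most $R:=z^{c_4+1}$.

Assume $(c_4+1)c_0\le c_1$. Expand $F$ in characters and apply (1) with $N=2Y$ and $I=(Y,Y+H]$. This gives
$$\sum_{\ell\in I}F(\ell)\log\ell=\sum_{n\in I}\big(\widehat F(1)-\widehat F(\tilde\chi)n^{\beta-1}\big)+O\big(\kappa UHe^{-c_3/((c_4+1)c_0)}\big).\tag{5}$$
The term containing $\tilde\chi$ is present only if $\tilde\chi$ exists and $\tilde f\mid W\Pi$. Note that $\kappa\le1$.

*Case 1: $\tilde\chi$ exists and $\tilde f\mid W$.* Then $\widehat F(\tilde\chi)=\tilde\chi(v)\widehat F(1)$. For $n\in I$ we have $n^{\beta-1}\le R^{\beta-1}=e^{-\kappa}$. So the main term in (5) is $\gg\kappa UH$. Also $\kappa\gg1/W$, because $\tilde f\le W$.

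*Case 2: otherwise.* If the term containing $\tilde\chi$ is present, then some prime $q\mid\Pi$ divides $\tilde f$. Factor $\widehat F_0(\tilde\chi)$ by the Chinese remainder theorem. The factor at $q$ has absolute value $1/(q-1)$, while the corresponding factor of $U$ is $(q-2)/(q-1)$. Every other factor is bounded in absolute value by its counterpart in $U$.

Since $q\ge5$, this gives $|\widehat F_0(\tilde\chi)|\le U/3$, and so $|\widehat F(\tilde\chi)|\le U/2$ by (4). Whether or not the term is present, the main term in (5) is therefore $\gg UH$.

All the implied constants are absolute. So if $c_0$ is small enough, the error in (5) is at most half the main term in both cases. Thus $\sum_{\ell\in I}F_0(\ell)\log\ell\gg UH/W$, and the lemma follows. ∎

## 4. Choosing the last prime

Given $0<\delta<1/6$, we put
$$A=\frac{6}{\delta c_0}.$$
The next proposition assumes nothing about the sets $\mathcal B_i$ except their size.

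**Proposition 8.** *Let $Z$ be large in terms of $a$ and $\delta$. Let $K\le Z$, and let $\mathcal B_1,\dots,\mathcal B_K$ be sets of integers in $[1,Z]$ with $|\mathcal B_i|\ge Z^{1/2+3\delta}$. Let $M\le Z$ be a positive integer with $aM$ even, let $(v,M)=1$, and let $Z^A\le Y\le Z^{A+2}$.*

*Then there is a prime $\ell\equiv v\pmod M$ in $(Y,Y+Y/Z]$ with $\ell-a=dg$, where $d\mid M$, every prime factor of $g$ exceeds $Z$, and*
$$\Big|\sum_{m\in\mathcal B_i}\chi(m)\Big|\le Z^{-\delta}|\mathcal B_i|\tag{6}$$
*for every $i$ and every nonprincipal character $\chi\bmod g$.*

*Proof.* Call an integer $e>1$ *bad* if (6) fails for some $i$ and some primitive character $\chi\bmod e$.

**Step 1: bad integers are rare.** We claim that
$$\#\{e\le G:\ e\text{ bad}\}\le Z^2G^{1-2\delta}\qquad(2\le G\le3Y).\tag{7}$$
Let $k$ be the least positive integer with $Z^k\ge G^2$. Then $Z^k\le ZG^2$ and $k\le2A+6$.

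Fix $i$, and let $\rho(n)$ count the ways to write $n$ as an ordered product of $k$ elements of $\mathcal B_i$. Then $\rho$ is supported on $n\le Z^k$, and
$$\sum_n\rho(n)\chi(n)=\Big(\sum_{m\in\mathcal B_i}\chi(m)\Big)^k.$$
Since $k$ is bounded, the divisor bound gives $\rho(n)\le Z^{1/4}$. Hence $\sum\rho(n)^2\le Z^{1/4}|\mathcal B_i|^k$.

By the large sieve, the number of primitive characters of conductor at most $G$ that violate (6) for this $i$ is at most
$$\frac{2Z^k\cdot Z^{1/4}|\mathcal B_i|^k}{(Z^{-\delta}|\mathcal B_i|)^{2k}}\le2Z^{1/4}Z^{k(1/2-\delta)}\le2Z^{1/4}(ZG^2)^{1/2-\delta}\le ZG^{1-2\delta}.$$
Summing over $i$ proves (7).

**Step 2: there are many candidates.** Put $W=6|a|M^2\le Z^3$. Choose a reduced class $v'\bmod W$ with $v'\equiv v\pmod M$ such that, for every prime $q\mid W$,
$$v'\not\equiv a\pmod{q^{j+1}},\qquad\text{where }q^j\,\|\,M.$$
Note that $q^{j+1}\mid W$. The choice can be made prime by prime:

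- If $j\ge1$, then $v\bmod q^j$ has $q\ge2$ lifts modulo $q^{j+1}$, all of them units.
- If $j=0$ and $q$ is odd, there are at least two units modulo $q$.
- If $j=0$ and $q=2$, then $a$ is even and any odd $v'$ works.

Put $H=Y/Z$ and $z=Y^{c_0}\ge Z^{6/\delta}$. Lemma 7, applied to the class $v'\bmod W$, gives at least $HZ^{-7}$ primes $\ell$. Call them *candidates*.

For a candidate, write $\ell-a=dg$, where $d$ is composed of primes dividing $W$ and $(g,W)=1$. Then $d\mid M$ by the choice of $v'$, and every prime factor of $g$ exceeds $z$.

**Step 3: some candidate works.** Any bad divisor of $g$ lies in $(z,3Y]$. By (7) and dyadic summation, the number of integers $n\in(Y,Y+H]$ for which $n-a$ has a bad divisor in that range is at most
$$\sum_{\substack{z<e\le3Y\\e\text{ bad}}}\Big(\frac He+1\Big)\ll_\delta Z^2\big(Hz^{-2\delta}+Y^{1-2\delta}\big)\ll HZ^3z^{-2\delta}\le HZ^{-9}.$$
This is smaller than the number of candidates. So for some candidate, $g$ has no bad divisor.

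A nonprincipal character modulo this $g$ is induced by a primitive character modulo some $e\mid g$ with $e>1$. The two characters agree on $[1,Z]$, because $g$ has no prime factor up to $Z$. Hence (6) holds. ∎

## 5. Completing products to $(a,b)$-numbers

We first record the local conditions. A **seed** for $(a,b)$ is a triple $(s,Q,r)$ of positive integers such that, with $d_0=\gcd(r-a,Q)$:

- **(S1)** $s$ is squarefree, $s\mid Q$, $(r,Q)=1$, and every prime factor of $b$ divides $aQ$;
- **(S2)** for every prime $p\mid s$, the number $p-a$ divides both $Q$ and $sr-b$;
- **(S3)** $d_0\mid sr-b$, and every prime factor of $Q$ divides $Q/d_0$.

If every prime factor of $b$ divides $a$, then $(1,1,1)$ is a seed. A reader interested only in Carmichael numbers may take $a=b=s=Q=r=d_0=1$.

If $p\equiv r\pmod Q$, then $\gcd(p-a,Q)=d_0$. So $(p-a)/d_0$ is an integer coprime to $Q/d_0$, and (S3) gives
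$$\gcd\big((p-a)/d_0,\ Q\big)=1.\tag{8}$$

**Proposition 9.** *Fix $a,b$, a seed, and $0<\delta<1/6$. Let $Z$ be large, let $(A+3)/\delta\le K\le Z$, and let $E\le Z/Q$ be a positive integer coprime to $bQ$. Let $\mathcal P_1,\dots,\mathcal P_K$ be disjoint sets of primes $p$ satisfying*
$$p\equiv r\pmod Q,\qquad p\nmid E,\qquad p-a\mid d_0E.$$
*For each $i$, let $\mathcal B_i\subset[2,Z]$ be a set of at least $Z^{1/2+3\delta}$ products of distinct primes from $\mathcal P_i$. Suppose that all elements of $\mathcal B_i$ are $1\bmod Q$ and lie in a single class $w_i\bmod E$.*

*Then for every $Y\in[Z^A,Z^{A+2}]$ there is a prime $\ell\equiv r\pmod Q$ in $(Y,Y+Y/Z]$ for which there are at least $(6Y)^{-1}\prod_i|\mathcal B_i|$ distinct $(a,b)$-numbers of the form*
$$n=s\,\ell\,m_1\cdots m_K,\qquad m_i\in\mathcal B_i.$$

*Proof.* Put $M=QE$. The set $\mathcal P_1$ contains an odd prime $p$, and $p-a\mid M$. So $aM$ is even. The numbers $s,b,w_i$ are coprime to $E$, so the conditions
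$$v\equiv r\pmod Q,\qquad s\,v\,w_1\cdots w_K\equiv b\pmod E$$
define a reduced class $v\bmod M$. Take $\ell$ and the factorization $\ell-a=dg$ from Proposition 8. Since $d\mid QE$ and $\gcd(\ell-a,Q)=d_0$, we have $d\mid d_0E$.

Every $n=s\ell m_1\cdots m_K$ is squarefree and composite, and distinct tuples $(m_i)$ give distinct $n$. Moreover $n\equiv sr\pmod Q$ and $n\equiv b\pmod E$.

By (S3), $d_0E\mid n-b$. So $d\mid n-b$, and $p-a\mid n-b$ for every prime $p\mid m_1\cdots m_K$. By (S2), the same holds for every prime $p\mid s$.

Since $(d,g)=1$, it remains only to arrange that $g\mid n-b$. As $\ell\equiv a\pmod g$, this says
$$m_1\cdots m_K\equiv b\,(sa)^{-1}\pmod g.$$
The right side is a well-defined reduced class, because every prime factor of $g$ exceeds $Z$. By orthogonality of characters and (6), the number of tuples satisfying this congruence is at least
$$\Big(\frac1{\varphi(g)}-Z^{-\delta K}\Big)\prod_i|\mathcal B_i|\ \ge\ \Big(\frac1{3Y}-Z^{-A-3}\Big)\prod_i|\mathcal B_i|\ \ge\ \frac1{6Y}\prod_i|\mathcal B_i|.\qquad∎$$

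## 6. The counting theorem

Theorem 1 is the case $(s,Q,r)=(1,1,1)$ of the following result.

**Theorem 10.** *Let $(s,Q,r)$ be a seed for $(a,b)$, and let $0<\theta<1/2$. Suppose that*
$$\#\{p\le x:\ p\equiv r\ (\mathrm{mod}\ Q),\ P^+(p-a)\le x^\theta\}\ge x^{1-o(1)}.\tag{9}$$
*Consider the $(a,b)$-numbers $n\equiv sr\pmod Q$ for which every prime factor of $n/s$ is $r\bmod Q$. For every $\varepsilon>0$, they have exponent $1-\theta-\varepsilon$ in short intervals.*

*Proof.* Fix $\delta>0$ with $\theta+6\delta\le1/2$ and $5\delta\le\varepsilon$. For large $X$ put
$$K=\lceil(A+3)/\delta\rceil,\qquad Z=X^{1/(K+A+1)},\qquad x=(\log Z)^{1/(\theta+\delta)}.$$

**The primes.** Let $\mathcal P$ be the larger half of the primes counted in (9). Then $|\mathcal P|=x^{1-o(1)}$, and the least element of $\mathcal P$ is also $x^{1-o(1)}$. Split $\mathcal P$ into $K$ sets $\mathcal P_i$ of nearly equal size. Put
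$$E=\operatorname{lcm}\{(p-a)/d_0:\ p\in\mathcal P\}.$$
By (8), $E$ is coprime to $Q$. It is coprime to $a$, since every $p\in\mathcal P$ exceeds $|a|$. By (S1), it is therefore coprime to $b$.

All prime factors of $E$ are at most $x^\theta$. So no $p\in\mathcal P$ divides $E$, and
$$\log E\le\pi(x^\theta)\log(2x)\ll x^\theta=o(\log Z).$$

**The products.** Let $t$ be the largest multiple of $\varphi(Q)$ with $x^t\le Z$. Then $x^t=Z^{1-o(1)}$ and $t\le\log Z=x^{\theta+\delta}$.

Every product of $t$ distinct primes from $\mathcal P_i$ lies in $[Z^{1-o(1)},Z]$ and is congruent to $r^t\equiv1\pmod Q$. The number of these products is
$$\binom{|\mathcal P_i|}{t}\ge\Big(\frac{|\mathcal P_i|}t\Big)^t\ge Z^{1-\theta-\delta-o(1)}.$$

Cover $[1,Z]$ by $O(Z^\delta\log Z)$ intervals of the form $[V,(1+Z^{-\delta})V]$. By the pigeonhole principle, there is a set $\mathcal B_i$ of these products that lies in one such interval and in one class modulo $E$, with
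$$|\mathcal B_i|\ge Z^{1-\theta-3\delta}\ge Z^{1/2+3\delta}.$$

**The last prime.** Let $V_i=\min\mathcal B_i$ and $Y=X/(sV_1\cdots V_K)$. Since $K$ is fixed, $Y=Z^{A+1+o(1)}$, so Proposition 9 applies. The numbers $n$ that it produces satisfy the required congruences, and
$$X<n\le X(1+Z^{-\delta})^{K+1}\le X+X^{1-c},\qquad c=\frac{\delta}{2(K+A+1)}.$$
Since $A+3\le\delta K$, their number is at least
$$Z^{K(1-\theta-3\delta)-A-3}\ge Z^{K(1-\theta-4\delta)}\ge X^{(1-\theta-4\delta)/(1+\delta)}\ge X^{1-\theta-5\delta}.\qquad∎$$

Corollaries 2 and 3 follow from Theorem 1. For the bounds on $C(X)$, apply it at $X/2$ with a slightly larger exponent.

## 7. Proofs of Theorems 4 and 5

We need smooth shifted primes in a fixed progression, with some $\theta<1/2$. The following standard argument suffices.

**Lemma 11.** *If $(r,Q)=1$, then (9) holds for some $\theta<1/2$.*

*Proof.* Let $\theta=1/2-\eta$, where $0<\eta\le1/10$. Let $\ell$ run over the primes in $(x^\theta/2,x^\theta]$, and put $\sigma=\sum_\ell1/(\ell-1)\asymp1/\log x$.

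Consider the pairs $(p,\ell)$ with $|a|<p\le x$, $p\equiv r\pmod Q$ and $\ell\mid p-a$. By the Bombieri–Vinogradov theorem, their number is
$$(1+o(1))\frac{\sigma x}{\varphi(Q)\log x}.$$

If $p-a$ has a prime factor $q>x^\theta$, then $p-a=\ell jq$ with $j\le4x^{2\eta}$. Apply (3) with $h=\ell j$ and $y=2x/(\ell j)\ge x^\theta/2$. For large $x$, the number of such pairs is
$$\ll_a\sum_\ell\sum_{j\le4x^{2\eta}}\frac{x}{\varphi(\ell)\varphi(j)\log^2x}\ll\frac{\eta\,\sigma x}{\log x}.$$

Choose $\eta$ small in terms of $a$ and $Q$. Then $\gg x/\log^2x$ pairs have $P^+(p-a)\le x^\theta$. Each $p$ occurs in at most two pairs, which proves (9). ∎

So whenever $(a,b)$ has a seed, Theorem 10 applies with $\varepsilon=1/2-\theta$ and gives exponent $1/2$ in short intervals. It remains to find seeds.

*Proof of Theorem 4.* Suppose first that $a$ is odd, $b$ is even, and $n$ is an $(a,b)$-number. Then $n$ has an odd prime factor $p$, and $p-a$ is even. So $n-b$ is even, and hence $2\mid n$.

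For every prime $p\mid n$, the number $\gcd(p-a,b)$ divides both $n-b$ and $b$, so it divides $n$. By induction, every $p\in T$ divides $n$, and each corresponding $\gcd(p-a,b)$ is squarefree. Thus $(a,b)$ is not obstructed.

Conversely, let $(a,b)$ be unobstructed. We construct a seed.

*Suppose $a$ is even or $b$ is odd.* Take $s=1$, and let $Q$ be the product of the primes dividing $b$. Choose $r\not\equiv0,a\pmod q$ for every $q\mid Q$. This is possible for $q=2$ as well, since then $a$ is even. Here $d_0=1$, and (S1)–(S3) hold.

*Suppose $a$ is odd and $b$ is even.* No prime of $T$ divides $a$. Indeed $2\nmid a$, and if $p\nmid a$ then $p-a$ is coprime to $a$. In particular $p-a\neq0$ for $p\in T$. Put
$$s=\prod_{p\in T}p,\qquad L=\operatorname*{lcm}_{p\in T}|p-a|,\qquad Q=L\prod_{q\mid bL}q^2 .$$
Note that $s\mid b$. Let $\nu_q$ denote the $q$-adic valuation. For each $q\mid Q$, put $w=\nu_q(L)$, so that $\nu_q(Q)=w+2$. By the Chinese remainder theorem, it suffices to find a unit $r\bmod q^{w+2}$ with
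$$\nu_q(r-a)\le w+1,\qquad \nu_q(sr-b)\ge\max\{w,\ \nu_q(r-a)\}.$$
There are three cases.

1. $\nu_q(s)=\nu_q(b)$. Take $r\equiv b/s\pmod{q^{w+1}}$, and choose a lift with $r\not\equiv a\pmod{q^{w+2}}$.
2. $q\mid b$ and $q\nmid s$. Then $q$ is odd, and $w=0$ by the definition of $T$. Take $r\not\equiv0,a\pmod q$.
3. $q\mid s$ and $q^2\mid b$. Then $w\le1$, because $(a,b)$ is unobstructed. Take any unit $r\not\equiv a\pmod{q^2}$. Then $\nu_q(sr-b)=1$.

This gives a seed and completes the proof. ∎

*Proof of Theorem 5.* Let $\alpha=8\cdot3\cdot7\cdot11\cdot19\cdot43\cdot67\cdot163$. We use the following criterion ([EPT]; see [W1, §3]). A squarefree composite $n$ with an odd number of prime factors is an elliptic Carmichael number if $\alpha\mid p+1$ and $p+1\mid n+1$ for every $p\mid n$.

The triple $(1,\alpha^2,\alpha-1)$ is a seed for $(-1,-1)$, with $d_0=\alpha$. Each number $n$ given by Theorem 10 is $-1\bmod\alpha$, and so is each of its prime factors. Hence $n$ has an odd number of prime factors, and the criterion applies.

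Now let $h\bmod k$ be a reduced class. Choose $r\equiv h\pmod k$ with $r\not\equiv1\pmod{q^{j+1}}$ whenever $q^j\,\|\,k$ and $j\ge1$. Then $(1,k^2,r)$ is a seed for $(1,1)$, and the resulting Carmichael numbers are $h\bmod k$. ∎

## 8. Proof of Theorem 6

The upper bound is known unconditionally [P]. For the lower bound, take $a=b=1$, the seed $(1,1,1)$, and $\delta=1/10$. Write $L=\log\log X$ and put
$$K=\lceil L^2\rceil,\qquad Z=X^{1/(K+A+1)},\qquad e^u=\frac{\log X}{L^6},\qquad x=e^{u^2}.$$
Then $u\sim L$ and $\log Z\sim(\log X)/L^2$.

Split the primes $p\in(e^u,x]$ with $P^+(p-1)\le e^u$ into $K$ nearly equal sets $\mathcal P_i$. By hypothesis, each set has at least $xu^{-(1+o(1))u}$ elements. Let $E$ be the least common multiple of all the numbers $p-1$. None of these primes divides $E$, and
$$\log E\le u^2e^u=o\big((\log Z)/u\big).$$

Let $t=\lfloor(\log Z)/u^2\rfloor$, so that $t=u^{o(u)}$. Among the products of $t$ distinct primes from $\mathcal P_i$, let $\mathcal B_i$ consist of those in the most popular class modulo $E$. Then
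$$|\mathcal B_i|\ge E^{-1}\big(xu^{-(1+o(1))u}\big)^t=Z^{1-(1+o(1))(\log u)/u}.$$

Apply Proposition 9 with $Y=Z^A$. The resulting Carmichael numbers are at most $2Z^{K+A}\le X$. Since $1/K=o((\log L)/L)$, their number is at least
$$\tfrac16Z^{K(1-(1+o(1))(\log u)/u)-A}=X^{1-(1+o(1))(\log L)/L}.\qquad∎$$

## References

[AGP] W. R. Alford, A. Granville and C. Pomerance, *There are infinitely many Carmichael numbers*, Ann. of Math. 139 (1994), 703–722.

[BH] R. C. Baker and G. Harman, *Shifted primes without large prime factors*, Acta Arith. 83 (1998), 331–361.

[EPT] A. Ekstrom, C. Pomerance and D. Thakur, *Infinitude of elliptic Carmichael numbers*, J. Aust. Math. Soc. 92 (2012), 45–60.

[E1] P. Erdős, *On the normal number of prime factors of $p-1$ and some related problems concerning Euler's $\varphi$-function*, Quart. J. Math. 6 (1935), 205–213.

[E2] P. Erdős, *On pseudoprimes and Carmichael numbers*, Publ. Math. Debrecen 4 (1956), 201–206.

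[Ga] P. X. Gallagher, *A large sieve density estimate near $\sigma=1$*, Invent. Math. 11 (1970), 329–339.

[GP] A. Granville and C. Pomerance, *Two contradictory conjectures concerning Carmichael numbers*, Math. Comp. 71 (2002), 883–908.

[GT] L. Grimmelt and J. Teräväinen, *The exceptional set in Goldbach's problem with almost twin primes*, arXiv:2207.08805.

[HR] H. Halberstam and H.-E. Richert, *Sieve Methods*, Academic Press, 1974.

[Ha] G. Harman, *Watt's mean value theorem and Carmichael numbers*, Int. J. Number Theory 4 (2008), 241–248.

[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, AMS Colloquium Publications 53, 2004.

[L1] D. Larsen, *Bertrand's postulate for Carmichael numbers*, arXiv:2111.06963.

[L2] D. Larsen, *Carmichael numbers in all possible arithmetic progressions*, arXiv:2504.09056.

[LZ] S. Li and Z. Zhuang, *Coprime pairs with equal sum of divisors, assuming smooth shifted primes*, arXiv:2610.15674.

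[Li] J. D. Lichtman, *Primes in arithmetic progressions to large moduli, and shifted primes without large prime factors*, arXiv:2211.09641.

[MV] H. L. Montgomery and R. C. Vaughan, *The exceptional set in Goldbach's problem*, Acta Arith. 27 (1975), 353–370.

[O] OpenAI, *Weighted dilation graphs, smooth shifted primes and totient fibers*, preprint, 2026.

[P] C. Pomerance, *On the distribution of pseudoprimes*, Math. Comp. 37 (1981), 587–593.

[W1] T. Wright, *There are infinitely many elliptic Carmichael numbers*, Bull. Lond. Math. Soc. 50 (2018), 791–800.

[W2] T. Wright, *Variants of Korselt's criterion*, arXiv:1411.6583.

[W3] T. Wright, *$(a,a)$-Carmichael numbers and greatest common divisors of $p-a$*, arXiv:2607.02738.
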